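\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{esint}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newenvironment{pf}{\noindent{\sc Proof}.\enspace}{\rule{2mm}{2mm}\medskip}
\newenvironment{pfn}[1]{\noindent{\sc Proof of #1}.\enspace}{\rule{2mm}{2mm}\medskip}
\newcommand{\D}{\Delta}
\newcommand{\n}{\nabla}
\newcommand{\e}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\DeclareMathOperator{\dv}{div}
\numberwithin{equation}{section}

\begin{document}

\title[Existence and compactness]{Existence and compactness results for critical metrics of the Paneitz determinant and the half-torsion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
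The regularized determinant of the Paneitz operator and Cheeger's half-torsion are unbounded above and below in every four-dimensional conformal class. We show that, on every closed four-manifold, both functionals are coercive and satisfy the Palais--Smale condition under an upper bound on the scalar curvature. We use this to construct critical metrics without symmetry or perturbation assumptions. They exist on every closed locally conformally flat four-manifold of non-negative Euler characteristic. They also exist in classes of negative Yamabe invariant and non-negative total $Q$-curvature, under an explicit bound on the Weyl tensor. For the Paneitz determinant this covers every metric with sectional curvature in $[-4,-1]$.

We also prove that a hyperbolic metric is, up to scale, the only critical point and the only minimizer among conformal metrics of non-positive scalar curvature. The main tool is an integral inequality, which we prove with a second order flow.
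\end{abstract}

\maketitle

\section{Introduction}

Let $A_g$ be a non-negative elliptic operator attached to a closed Riemannian manifold $(M,g)$, with non-zero eigenvalues $\lambda_j$. The series $\zeta(z)=\sum\lambda_j^{-z}$ has a meromorphic continuation which is regular at the origin, and one sets $\log\det A_g=-\zeta'(0)$. For the Laplacian on a surface, Polyakov \cite{Pol} computed how this number changes with the conformal factor. Osgood--Phillips--Sarnak \cite{OPS} then showed that each conformal class contains an extremal metric of given area, and that it has constant curvature. We study the corresponding existence problem for two determinants in dimension four.

\subsection{Four dimensions}

From now on $(M,g)$ is a closed connected four-manifold. We write $\D=\dv\n$ and $|W|^2=W_{ijkl}W^{ijkl}$, and $\overline w$ is the mean of $w$. A hat refers to the metric $\hat g=e^{2w}g$. The Paneitz operator and the $Q$-curvature are
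$$
P=\D^2-\dv\big(\tfrac23Rg-2Ric\big)\n,\qquad Q=\tfrac1{12}\big(-\D R+R^2-3|Ric|^2\big),
$$
and one has
\begin{equation}\label{laws}
2\hat Qe^{4w}=Pw+2Q,\qquad \hat Re^{2w}=R-6\big(\D w+|\n w|^2\big).
\end{equation}

Branson--{\O}rsted \cite{BO} found that the analogue of Polyakov's action is a combination $F=\gamma_1I+\gamma_2II+\gamma_3III$, with coefficients depending on the operator, of
\begin{align*}
I[w]&=4\int w|W|^2-\Big(\int|W|^2\Big)\log\fint e^{4w},\\
II[w]&=\int wPw+4\int Qw-\Big(\int Q\Big)\log\fint e^{4w},\\
III[w]&=12\int\big(\D w+|\n w|^2\big)^2-4\int\big(w\D R+R|\n w|^2\big).
\end{align*}
We take this as the definition of $F$, and do not consider the corrections caused by a non-constant kernel. The functional $F$ is unchanged when a constant is added to $w$. It is of class $C^1$ on $W^{2,2}$, by the Sobolev and Moser--Trudinger embeddings. Setting
$$
U=\gamma_1|W|^2+\gamma_2Q-\gamma_3\D R,\qquad \kappa=-\int U,
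$$
the number $\kappa$ is a conformal invariant, and for smooth $w$
\begin{equation}\label{var}
F'[w]\psi=4\int\Big(\hat U+\frac{\kappa}{Vol(\hat g)}\Big)\psi\,dv_{\hat g}.
\end{equation}
Thus $\hat g$ is \emph{critical} exactly when its $U$-curvature is constant.

\subsection{Earlier existence results}

When $\gamma_2$ and $\gamma_3$ have the same sign, as they do for the conformal Laplacian, Chang--Yang \cite{CY} obtained extremals under a bound on $\kappa$. Esposito--Malchiodi \cite{EM} proved compactness and existence for $\gamma_2/\gamma_3\geq6$ and $\kappa$ outside a discrete set. In classes of positive Yamabe invariant, Chang--Gursky--Yang \cite{CGY02} treated related equations with $\gamma_2/\gamma_3<-12$.

These results do not cover the determinant of the Paneitz operator, whose study was proposed by Connes \cite[IV.4.$\gamma$]{Con}, or Cheeger's half-torsion. The corresponding functionals $F_P$ and $F_\tau$ have coefficients
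$$
(-1/4,\,-14,\,8/3)\qquad\text{and}\qquad(-13,\,-248,\,116/3),
$$
see \cite{Bra,GM}. Both lie in the range $-12<\gamma_2/\gamma_3<0$. Gursky--Malchiodi \cite{GM} showed that $F_P$ and $F_\tau$ are unbounded in both directions in every conformal class. They also found a non-round critical metric on $S^4$ by ODE methods, and noted that $W^{2,2}$-estimates for solutions or Palais--Smale sequences were missing even under symmetry. Further rotationally symmetric solutions, for $\gamma_2/\gamma_3$ close to zero, are due to Wu \cite{Wu}. The problem on general manifolds is posed at the end of the introduction of \cite{EM}. To our knowledge no existence theory has been available for it, apart from symmetric examples and their perturbations.

\subsection{The main results}

We treat the whole range $\gamma_3>0$, $-12\gamma_3<\gamma_2<0$. Dividing by $12\gamma_3$, we assume from now on that
\begin{equation}\label{norm}
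F=-\omega I-b\,II+\tfrac1{12}III,\qquad \omega\in\mathbb R,\quad 0<b<1,\quad a:=1-b.
\end{equation}
Then $\kappa=\int(\omega|W|^2+bQ)$, and
$$
(b,\omega)=\big(\tfrac7{16},\tfrac1{128}\big)\ \text{ for }F_P,\qquad (b,\omega)=\big(\tfrac{31}{58},\tfrac{13}{464}\big)\ \text{ for }F_\tau.
$$
For $\Lambda\in\mathbb R$, with $\hat Re^{2w}$ defined by \eqref{laws}, let
$$
\cA_\Lambda=\big\{w\in W^{2,2}\ :\ \overline w=0,\ \ \hat Re^{2w}\leq\Lambda\ \text{ a.e.}\big\}.
$$
Our first result says that compactness can only be lost through large positive scalar curvature. It needs no assumption on $(M,g)$, $\omega$ or $\kappa$.

\begin{theorem}\label{t:comp}
Let $F$ be as in \eqref{norm} and let $\Lambda\in\mathbb R$.

\smallskip\noindent $(i)$ There is $C$ such that $F[w]\geq\frac a2\int(\D w)^2-C$ on $\cA_\Lambda$.

\smallskip\noindent $(ii)$ If $w_k\in\cA_\Lambda$ and $F'[w_k]\to0$ in the dual of $W^{2,2}$, then a subsequence converges strongly in $W^{2,2}$ to a smooth critical point.

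\smallskip\noindent $(iii)$ The critical points of $F$ in $\cA_\Lambda$ form a compact subset of $C^\infty(M)$.
\end{theorem}

This suggests minimizing $F$ on $\cA_\Lambda$. The main result of the paper gives conditions under which the constraint is inactive.

\begin{theorem}\label{t:main}
Let $F$ be as in \eqref{norm}. Assume that $\kappa\geq0$, and that for some constant $s\geq0$
\begin{equation}\label{H}
R<-6s,\qquad\Big(1-\frac b4\Big)s^2+\frac a6\,sR+\omega|W|^2\leq0\qquad\text{on }M.
\end{equation}
Then $F$ attains its minimum on $\cA_{-6s}\cap C^\infty(M)$. For every minimizer $w$, the metric $\hat g=e^{2w}g$ has constant $U$-curvature and satisfies $\hat Re^{2w}<-6s$.

In particular, suppose that the Yamabe invariant is negative, that $\kappa\geq0$, and that $\omega\leq0$ or $W\equiv0$. Then $[g]$ contains a critical metric of negative scalar curvature, which minimizes $F$ among all conformal metrics of non-positive scalar curvature.
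\end{theorem}

The last assertion is the case $s=0$, applied to a representative with $R<0$. We single out two consequences.

\begin{corollary}\label{c:lcf}
Every closed locally conformally flat four-manifold with $\chi(M)\geq0$ admits a conformal metric which is critical for $F_P$. The same holds for $F_\tau$, and for each functional \eqref{norm}.
\end{corollary}

This includes every conformally flat structure on a closed hyperbolic manifold, or on a connected sum of orientable ones.

\begin{corollary}\label{c:pinch}
The class $[g]$ contains a critical metric of $F_P$ with negative scalar curvature in each of the following cases:

\smallskip\noindent $(i)$ $R$ is a negative constant, $\int Q\geq0$, and $|W|^2\leq\frac6{19}R^2$;

\smallskip\noindent $(ii)$ the sectional curvatures of $g$ lie in $[-4,-1]$.

\smallskip\noindent Case $(i)$ also holds for $F_\tau$, with $\frac{54}{871}$ in place of $\frac6{19}$.
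\end{corollary}

\noindent{\bf Remarks.}

\smallskip\noindent{\bf 1.} Let $\sigma_2$ be the second symmetric function of the Schouten tensor $\frac12(Ric-\frac R6g)$. For $\omega=0$ one has $U=\frac a2(2Q-\frac4a\sigma_2)$. Hence, for every $t<-4$, each conformal class with negative Yamabe invariant and $\int Q\geq0$ contains a metric with $2Q+t\sigma_2$ constant. This is the complement of the range $t\geq-4$ in which Wu \cite{Wu}, extending work of Case \cite{Case}, proved rigidity in positive Einstein classes.

\smallskip\noindent{\bf 2.} Since the constraint is strict, the solutions in Theorem \ref{t:main} are local minima of $F$ in the $C^2$-topology. By \cite{GM}, $F_P$ and $F_\tau$ have no global minima.

\smallskip\noindent{\bf 3.} We do not prove that every conformal class contains a critical metric. Our existence results leave open the case $\kappa<0$, the classes of non-negative Yamabe invariant with $W\not\equiv0$, and, for $\omega>0$, the negative classes in which no metric satisfies \eqref{H}.

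\subsection{Hyperbolic and Einstein metrics}

Branson--Chang--Yang \cite{BCY} proved that the round metric on $S^4$ is extremal for the determinant of the conformal Laplacian. Case \cite{Case} extended this to locally symmetric Einstein metrics with $R\geq0$. The next result is a counterpart for $F_P$ and $F_\tau$. It applies in particular to real and complex hyperbolic manifolds.

\begin{theorem}\label{t:uniq}
Let $F$ be as in \eqref{norm}.

\smallskip\noindent $(i)$ Suppose that $g$ is critical, $\kappa\geq0$ and $Ric\geq\frac R3g$. Then every critical metric $\hat g\in[g]$ with $\hat R\leq0$ is a constant multiple of $g$.

\smallskip\noindent $(ii)$ Suppose that $g$ is Einstein with $R<0$, and that either $\omega=0$, or $\omega>0$ and $|W|$ is constant. Then $(i)$ applies. Moreover $F[w]\geq0$ for every smooth $w$ with $\hat R\leq0$, with equality only for constants.
\end{theorem}

\subsection{An integral inequality}

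The leading part of $F$ is
$$
\int\big(\D w+|\n w|^2\big)^2-b\int(\D w)^2.
$$
The test functions of \cite{GM} show that the second term can dominate. This cannot happen under a one-sided bound.

\begin{theorem}\label{t:ineq}
Suppose that $Ric\geq-\rho g$ with $\rho\geq0$. Let $K>0$ and $\lambda=\max\{\frac34K,\frac43\rho\}$. If $w\in W^{2,2}$ satisfies
\begin{equation}\label{K}
\D w+|\n w|^2\geq-K\qquad\text{a.e.},
\end{equation}
then
\begin{equation}\label{key}
\int(\D w)^2\leq\int\big(\D w+|\n w|^2\big)^2+2\lambda\int|\n w|^2.
\end{equation}
\end{theorem}

The coefficient $1$ of the first term on the right is what allows us to treat every $b<1$.

The difference of the two sides of \eqref{key} agrees to leading order with a conformal primitive of $-\sigma_2$, up to a positive factor. Flows have been used to prove inequalities for such functionals in positive curvature by Guan--Wang \cite{GW} and Ge--Lin--Wang \cite{GLW}; see also \cite{GWW}. We borrow this strategy, and identity \eqref{square} below is a form of the concavity of $\sigma_2/\sigma_1$. Our flow is different, in that it involves the Hessian only through its trace. Controlling the sign of the scalar curvature by applying the maximum principle to the $U$-curvature equation goes back to Gursky \cite{Gur98} and to \cite{CGY02}. There the preserved sign is positive, while in our range it is negative.

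\subsection{Organization}

Theorem \ref{t:ineq} is proved in Section \ref{s:ineq}, and Theorem \ref{t:comp} in Section \ref{s:comp}. In Section \ref{s:main} we prove Theorem \ref{t:main}, by solving a problem with two obstacles and then removing them. Section \ref{s:cases} contains the proofs of the corollaries and of Theorem \ref{t:uniq}.

Throughout we abbreviate
$$
G=|\n w|^2,\qquad V=\D w+G,\qquad h=h_w=V-\tfrac R6=-\tfrac16\hat Re^{2w}.
$$

\section{The proof of Theorem \ref{t:ineq}}\label{s:ineq}

Inequality \eqref{key} states that
$$
\cE[w]:=\int\big(2\D w+G+2\lambda\big)G\geq0.
$$
We will deform $w$, without increasing $\cE$, until the integrand is pointwise non-negative.

\subsection{An upper bound}

\begin{lemma}\label{l:sup}
If $w\in W^{2,2}$ satisfies \eqref{K}, then
$$
\sup w-\overline w\leq C\big(1+\|\n w\|_2\big),\qquad C=C(g,K).
$$
\end{lemma}

\begin{pf}
The function $u=e^w$ belongs to $W^{2,p}$ for $p<2$, and $\D u\geq-Ku$. Hence $e^{Kt}e^{t\D}u$ is non-decreasing in $t$, and $u\leq e^Ke^{\D}u\leq C_0\int u$. Let $m=\sup u$, $\e=(2C_0|M|)^{-1}$ and $S=\{u\geq\e m\}$. Then $m\leq C_0m|S|+m/2$, so $|S|\geq(2C_0)^{-1}$. Averaging $w\geq\sup w+\log\e$ over $S$ gives
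$$
\sup w-\overline w\leq2C_0\|w-\overline w\|_1-\log\e,
$$
and the Poincar\'e inequality concludes the proof.
\end{pf}

\subsection{An auxiliary flow}

Set
$$
q=\frac{\D w}{G+K},
$$
so that strict inequality in \eqref{K} means $1+q>0$. Consider the equation
\begin{equation}\label{flow}
\partial_tw=-\frac{e^w}{1+q}.
\end{equation}

\begin{proposition}\label{p:flow}
For smooth initial data with $1+q>0$, equation \eqref{flow} has a smooth solution with $1+q>0$ for all $t\geq0$. Moreover $q\to0$ uniformly as $t\to\infty$.
\end{proposition}

\begin{pf}
The derivative of the right-hand side with respect to $\D w$ is
$$
\alpha=\frac{e^w}{(1+q)^2(G+K)}>0.
$$
So the equation is parabolic, and there is a smooth solution with $1+q>0$ on a maximal interval $[0,t_*)$.

Let $y=-\partial_tw=e^w/(1+q)$. Differentiating in $t$, we get
\begin{equation}\label{y}
\partial_ty=\alpha\big(\D y-2q\langle\n w,\n y\rangle\big)-y^2.
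\end{equation}
Thus $\partial_t(1/y)\geq1$ at a spatial minimum of $1/y$, and $\partial_t(1/y)\leq1$ at a spatial maximum. The same is true of $e^{-w}$. Indeed $\partial_te^{-w}=1/(1+q)$, while $q\leq0$ at a maximum of $w$ and $q\geq0$ at a minimum. Hence there are constants $0<c_1\leq c_2$ such that both $1/y$ and $e^{-w}$ take values in $[t+c_1,t+c_2]$. Since $1+q=e^w/y$,
\begin{equation}\label{q}
\frac{t+c_1}{t+c_2}\leq1+q\leq\frac{t+c_2}{t+c_1}.
\end{equation}

It remains to show that $t_*=\infty$. Differentiating \eqref{flow} in space and using Bochner's formula,
\begin{align*}
\partial_tG&=-2yG+2\alpha\big(\langle\n w,\n\D w\rangle-q\langle\n w,\n G\rangle\big)\\
&\leq\alpha\big(\D G-2q\langle\n w,\n G\rangle\big)+2\rho\,\alpha G.
\end{align*}
As $\alpha G\leq e^w(1+q)^{-2}\leq C$, the maximum principle gives $G\leq C(1+t)$.

Suppose that $t_*<\infty$. Then $w$, $\partial_tw$, $\n w$, $\D w$, $\alpha$ and $1/\alpha$ are bounded on $M\times[0,t_*)$. By the Krylov--Safonov estimate applied to \eqref{y} (see \cite{Lie}), $y$ is uniformly H\"older continuous on $M\times[t_*/2,t_*)$. The bound on $\D w$ gives a spatial H\"older bound for $\n w$. Interpolating with the bound on $\partial_tw$ gives one in time as well. Therefore
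$$
\D w=(G+K)\big(e^w/y-1\big)
$$
is uniformly H\"older continuous in space and time. By elliptic Schauder estimates and interpolation, so is $\n^2w$. Parabolic Schauder estimates for the differentiated equation now bound all derivatives of $w$ up to time $t_*$. In view of \eqref{q} the solution extends beyond $t_*$, a contradiction.
\end{pf}

\subsection{Monotonicity}

\begin{proposition}\label{p:mono}
The functional $\cE$ is non-increasing along \eqref{flow}.
\end{proposition}

\begin{pf}
Let $D=\dv(G\n w)=G\D w+2\n^2w(\n w,\n w)$. Integrating by parts and using Bochner's formula, we find $\cE'[w]\psi=4\int\mathcal S\psi$, where
\begin{align*}
\mathcal S&=\tfrac12\D G-\dv\big((\D w+G+\lambda)\n w\big)\\
&=|\n^2w|^2-(\D w)^2+Ric(\n w,\n w)-D-\lambda\D w.
\end{align*}
Introduce the tensor
$$
B=\Big(\frac G2+\frac K4\Big)g-dw\otimes dw.
$$
In dimension four,
$$
|B|^2=G^2+\frac{KG}2+\frac{K^2}4,\qquad 2\langle\n^2w,B\rangle=\Big(2G+\frac K2\Big)\D w-D,
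$$
and
$$
\Big(2G+\frac K2\Big)(G+K)-|B|^2-(G+K)^2=-\frac34K^2.
$$
Since $\D w=q(G+K)$, expanding the square gives
\begin{equation}\label{square}
|\n^2w|^2-(\D w)^2=|\n^2w-qB|^2-qD-\tfrac34K^2q^2.
\end{equation}
We also have $-\lambda\D w=-(1+q)\lambda\D w+\lambda q^2(G+K)$. Because $\lambda\geq\frac34K$, it follows that
$$
\mathcal S\geq-(1+q)\dv\big((G+\lambda)\n w\big)+(\lambda q^2-\rho)G.
$$
Multiplying by $e^w/(1+q)$ and integrating by parts,
\begin{align*}
-\frac14\frac{d}{dt}\cE&\geq\int e^w(G+\lambda)G+\int\frac{e^wG}{1+q}(\lambda q^2-\rho)\\
&=\int e^wG^2+\int\frac{e^wG}{1+q}\big[\lambda(1+q+q^2)-\rho\big].
\end{align*}
This is non-negative, since $1+q+q^2\geq\frac34$ and $\lambda\geq\frac43\rho$.
\end{pf}

\begin{pfn}{Theorem \ref{t:ineq}}
Suppose first that $w$ is smooth and that \eqref{K} is strict. Run the flow from $w$ until $q\geq-\frac12$ everywhere. At that time $2\D w+G+2\lambda\geq2\lambda-K\geq0$, so $\cE\geq0$. By Proposition \ref{p:mono}, $\cE[w]\geq0$.

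In the general case $u=e^w$ is bounded by Lemma \ref{l:sup}, and so $u\in W^{2,2}$. For $t>0$ the functions $u_t=e^{t\D}u$ are smooth, positive and uniformly bounded. For $\e>0$ they satisfy $\D u_t\geq-Ku_t>-K(u_t+\e)$. Hence the first case applies to $\log(u_t+\e)$. As $t\to0$ these functions converge in $W^{2,2}$ to $w_\e=\log(u+\e)$, so $\cE[w_\e]\geq0$. With $\theta=u/(u+\e)$ we have
$$
\n w_\e=\theta\,\n w,\qquad\D w_\e+|\n w_\e|^2=\theta V.
$$
Letting $\e\to0$, dominated convergence gives $\cE[w]\geq0$.
\end{pfn}

\section{The proof of Theorem \ref{t:comp}}\label{s:comp}

Let $T=2b\,Ric-\frac{1+2b}3Rg$ and $m_w=e^{4w}/\int e^{4w}$. Expanding \eqref{norm},
\begin{equation}\label{F}
F[w]=\int\big[V^2-b(\D w)^2+T(\n w,\n w)+4Uw\big]+\kappa\log\fint e^{4w},
\end{equation}
and therefore
\begin{equation}\label{dF}
\begin{split}
\tfrac12F'[w]\psi=\int\big[&(a\D w+G)\D\psi+2V\langle\n w,\n\psi\rangle\\
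&+T(\n w,\n\psi)+2(U+\kappa m_w)\psi\big].
\end{split}
\end{equation}
All functions in $\cA_\Lambda$ satisfy \eqref{K} with the same constant $K$.

\subsection{A priori estimates}

For $w\in\cA_\Lambda$, both $\frac14\log\fint e^{4w}$ and $\int wm_w$ lie between $0$ and $\sup w$. By Lemma \ref{l:sup} they are bounded by $C(1+\int G)$, and so is $|\int Uw|$.

Inequality \eqref{key} can be written as $\int G^2\leq2\int(V+\lambda)G$, which gives $\|G\|_2\leq2\|V\|_2+C$. Using \eqref{key} again, we obtain
$$
F[w]\geq a\|V\|_2^2-C(1+\|V\|_2),\qquad\|\D w\|_2^2\leq\|V\|_2^2+C(1+\|V\|_2).
$$
This proves part $(i)$.

Next, the leading terms of $F'[w]w$ are
$$
2a(\D w)^2+6G\D w+4G^2=2a(\D w)^2+G^2+3\big(V^2-(\D w)^2\big).
$$
So for every $w\in W^{2,2}$ satisfying \eqref{K}, Theorem \ref{t:ineq} yields
\begin{equation}\label{neh}
F'[w]w\geq2a\|\D w\|_2^2+\int G^2-C\int G+4\int(U+\kappa m_w)w.
\end{equation}
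In particular,
\begin{equation}\label{neh2}
F'[w]w\geq2a\|\D w\|_2^2-C\qquad\text{on }\cA_\Lambda.
\end{equation}

\subsection{Regularity}

Regularity results for equations of this type were proved in \cite{CGY99,UV}. We include a short argument which covers our coefficients and gives uniform estimates.

\begin{lemma}\label{l:reg}
Every critical point $w\in W^{2,2}$ of $F$ is smooth. A sequence of critical points which converges in $W^{2,2}$ converges in $C^\infty$.
\end{lemma}

\begin{pf}
By \eqref{dF}, in the sense of distributions
\begin{equation}\label{EL}
a\D^2w+\D G-2\dv(V\n w)=\dv(T\n w)-2(U+\kappa m_w).
\end{equation}
Write $\n w=X_0+X_1$ and $V=V_0+V_1$, where $X_0,V_0$ are smooth and $\|X_1\|_4+\|V_1\|_2<\e$. Consider
$$
\mathcal Lv=a\D^2v+v+\D\langle X_1,\n v\rangle-2\dv(V_1\n v).
$$
For $p=2$ and $p=3$, the H\"older and Sobolev inequalities show that the last two terms have norm at most $C\e$ as operators from $W^{2,p}$ to $W^{-2,p}$. So, for small $\e$, $\mathcal L:W^{2,p}\to W^{-2,p}$ is an isomorphism for both values of $p$. By \eqref{EL},
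$$
\mathcal Lw=w-\D\langle X_0,\n w\rangle+\dv\big(2V_0\n w+T\n w\big)-2(U+\kappa m_w).
$$
The right-hand side is in $W^{-2,3}$, since $\n w\in L^4$ and $m_w\in L^3$. Hence $w\in W^{2,3}$.

Now $G\in L^6$ and $V\n w\in L^{12/5}$. Since $W^{-1,12/5}\subset W^{-2,6}$, equation \eqref{EL} gives $w\in W^{2,6}\subset C^1$. From here on, \eqref{EL} shows that $w\in W^{j,6}$ implies $w\in W^{j+1,6}$, so $w$ is smooth.

If critical points $w_k$ converge in $W^{2,2}$, the same $X_0$ and $V_0$ can be used for all large $k$. All the estimates above are then uniform in $k$.
\end{pf}

\subsection{Strong convergence}

The next statement is slightly stronger than what is needed here, and will be used again in Section \ref{s:main}.

\begin{proposition}\label{p:ps}
Let $w_k\in\cA_\Lambda$ be bounded in $W^{2,2}$. Suppose that $F'[w_k]\psi\to0$ for each smooth $\psi$, and that $\limsup F'[w_k]w_k\leq0$. Then a subsequence converges in $W^{2,2}$ to a smooth critical point $w\in\cA_\Lambda$.
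\end{proposition}

\begin{pf}
Along a subsequence, $w_k\to w$ weakly in $W^{2,2}$, strongly in $W^{1,3}$, and almost everywhere. By Lemma \ref{l:sup} the $w_k$ are uniformly bounded above. For smooth $\psi$ we can thus pass to the limit in each term of \eqref{dF}. So $w$ is a critical point, and it is smooth by Lemma \ref{l:reg}.

Now use $\hat g=e^{2w}g$ as background metric, and let $\hat F$ be the corresponding functional. The functions $v_k=w_k-w$ satisfy
$$
\D_{\hat g}v_k+|\n v_k|^2_{\hat g}=e^{-2w}(h_{w_k}-h_w)\geq-C.
$$
By \eqref{var} and density, $\hat F'[v_k]=F'[w_k]$. Hence
$$
\limsup\hat F'[v_k]v_k=\limsup\big(F'[w_k]w_k-F'[w_k]w\big)\leq0.
$$
Apply \eqref{neh} to $\hat F$ and $v_k$. Its last two terms tend to zero, because $v_k\to0$ in $W^{1,2}$ and the $v_k$ are uniformly bounded above. Therefore $\D_{\hat g}v_k\to0$ in $L^2$, and the convergence is strong. In particular $w\in\cA_\Lambda$.
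\end{pf}

A sequence as in part $(ii)$ of Theorem \ref{t:comp} is bounded by \eqref{neh2}, so Proposition \ref{p:ps} applies to it. Part $(iii)$ follows from $(ii)$ and Lemma \ref{l:reg}. This completes the proof.

\section{The proof of Theorem \ref{t:main}}\label{s:main}

In this section we assume $\kappa\geq0$ and \eqref{H}. The constraint defining $\cA_{-6s}$ reads $h\geq s$.

\subsection{An auxiliary problem}

For $N>\max(-R/6)$ let
$$
\cC_N=\Big\{w\in\bigcap_{p<\infty}W^{2,p}\ :\ \overline w=0,\ \ s\leq h_w\leq N\ \text{ a.e.}\Big\}.
$$
This set contains $0$. For $w\in\cC_N$, the function $u=e^w$ solves
\begin{equation}\label{u}
\D u=\big(h+\tfrac R6\big)u,\qquad\min u\leq1\leq\max u.
\end{equation}
By the Harnack inequality and elliptic estimates, $\cC_N$ is bounded in every $W^{2,p}$. A minimizing sequence for $F$ in $\cC_N$ thus has a subsequence converging in $C^1$, and weakly in each $W^{2,p}$, to an element of $\cC_N$. The coefficient of $(\D w)^2$ in \eqref{F} is $a>0$, so the limit is a minimizer.

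Integrating \eqref{u} and using $s<-R/6<N$, we also see that
\begin{equation}\label{pos}
|\{h>s\}|>0\quad\text{and}\quad|\{h<N\}|>0\qquad\text{for all }w\in\cC_N.
\end{equation}

We now write the first variation in a form adapted to the constraint. Let
$$
H=e^{-2w}h=-\tfrac16\hat R,\qquad\cD\psi=\dv(e^{2w}\n\psi)=e^{4w}\D_{\hat g}\psi.
$$
Let $\hat E$ be the trace-free Ricci tensor of $\hat g$, that is, the trace-free part of $Ric-2\n^2w+2\,dw\otimes dw$. Since $\hat Q=\frac12\D_{\hat g}H+\frac34H^2-\frac14|\hat E|_{\hat g}^2$, formula \eqref{var} becomes
\begin{equation}\label{dF2}
F'[w]\psi=\int\big(2aH\,\cD\psi+f\psi\big),
\end{equation}
where, with norms taken in $g$,
\begin{equation}\label{f}
f=-3bh^2+b|\hat E|^2-4\omega|W|^2+4\kappa m_w.
\end{equation}
By approximation \eqref{dF2} holds for all $w\in\cC_N$ and $\psi\in W^{2,2}$, and $f$ is then in every $L^p$.

\begin{lemma}\label{l:kkt}
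Let $w$ minimize $F$ on $\cC_N$. There is a function $Z$, belonging to every $W^{2,p}$, such that $2a\cD Z=-f$ and
\begin{equation}\label{kkt}
Z\leq H\ \text{ a.e. on }\{h<N\},\qquad Z\geq H\ \text{ a.e. on }\{h>s\}.
\end{equation}
\end{lemma}

\begin{pf}
Taking $\psi=1$ in \eqref{dF2} gives $\int f=0$. Hence $2a\cD Z=-f$ has a solution, unique up to a constant, and
\begin{equation}\label{dF3}
F'[w]\psi=2a\int(H-Z)\,\cD\psi.
\end{equation}
Let $\e>0$, and let $S_1\subset\{h<N-\e\}$ and $S_2\subset\{h>s+\e\}$ have positive measure. Solve
$$
\cD\eta=\frac{\mathbf 1_{S_1}}{|S_1|}-\frac{\mathbf 1_{S_2}}{|S_2|},
$$
and put $w_t=w+\log(1+t\eta)$. A direct computation gives
$$
h_{w_t}=h+\frac{t\,e^{-2w}\cD\eta}{1+t\eta}.
$$
For small $t>0$ the last term is uniformly small. It can be positive only on $S_1$ and negative only on $S_2$. So $w_t-\overline{w_t}\in\cC_N$, and $F'[w]\eta\geq0$. By \eqref{dF3} this means that $\fint_{S_1}(H-Z)\geq\fint_{S_2}(H-Z)$. As $\e$, $S_1$ and $S_2$ are arbitrary,
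$$
\operatorname*{ess\,inf}_{\{h<N\}}(H-Z)\geq\operatorname*{ess\,sup}_{\{h>s\}}(H-Z).
$$
Both numbers are finite by \eqref{pos}. Adding a suitable constant to $Z$ gives \eqref{kkt}.
\end{pf}

\subsection{The lower obstacle}

\begin{proposition}\label{p:low}
Let $w$ minimize $F$ on $\cC_N$. There is a bounded function $\mu\geq0$, vanishing a.e.\ on $\{h<N\}$, such that
\begin{equation}\label{mu}
F'[w]\psi=-2a\int\mu\,\big(\D\psi+2\langle\n w,\n\psi\rangle\big)\qquad\text{for all }\psi\in W^{2,2}.
\end{equation}
\end{proposition}

\begin{pf}
Let $Z$ be as in Lemma \ref{l:kkt}, and set $\xi=Z-se^{-2w}$. We have $\cD(e^{-2w})=-2\D w$ and $\D w\leq h+R/6$. Using \eqref{f} with $\kappa\geq0$, and then \eqref{H}, we find
\begin{equation}\label{mp}
\begin{split}
2a\,\cD\xi=-f+4as\D w&\leq3bh^2+4\omega|W|^2+4as\big(h+\tfrac R6\big)\\
&\leq(h-s)\big[3b(h+s)+4as\big].
\end{split}
\end{equation}
By \eqref{kkt}, $\xi>0$ a.e.\ on $\{h>s\}$. Hence a.e.\ on $\{\xi<0\}$ we have $h=s$, and so $\cD\xi\leq0$. With $\xi^-=\max\{-\xi,0\}$ this gives
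$$
\int e^{2w}|\n\xi^-|^2=\int\xi^-\,\cD\xi\leq0.
$$
So $\xi^-$ is constant, and the constant is zero by \eqref{pos}.

It follows that $Z\geq H$ on $\{h=s\}$ as well. By \eqref{kkt}, the function $\mu=e^{2w}(Z-H)$ is then non-negative and vanishes a.e.\ on $\{h<N\}$. Formula \eqref{mu} is \eqref{dF3}.
\end{pf}

\subsection{The upper obstacle}

For each large integer $N$ let $w_N$ minimize $F$ on $\cC_N$, and let $\mu_N$ be given by Proposition \ref{p:low}. Since $F[w_N]\leq F[0]=0$, Theorem \ref{t:comp}$(i)$ shows that the $w_N$ are bounded in $W^{2,2}$. Consequently $|F'[w_N]w_N|\leq C$.

Take $\psi=w_N$ in \eqref{mu}. As $h_{w_N}=N$ a.e.\ on $\{\mu_N>0\}$, we get
$$
F'[w_N]w_N=-2a\int\mu_N\Big(N+\frac R6+|\n w_N|^2\Big)\leq0.
$$
Therefore
$$
\int\mu_N\leq\frac CN,\qquad\int\mu_N|\n w_N|^2\leq C,\qquad\int\mu_N|\n w_N|\leq\frac C{\sqrt N}.
$$
By \eqref{mu}, $F'[w_N]\psi\to0$ for every smooth $\psi$. Proposition \ref{p:ps} now shows that a subsequence converges in $W^{2,2}$ to a smooth critical point $w\in\cA_{-6s}$. Every smooth $v\in\cA_{-6s}$ lies in $\cC_N$ for large $N$, so $F[w]=\lim F[w_N]\leq F[v]$. Thus the minimum is attained.

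Finally, let $w$ be any minimizer of $F$ on $\cA_{-6s}\cap C^\infty(M)$. The numbers $F[w_N]$ are non-increasing and converge to $F[w]$, so $w$ minimizes $F$ on $\cC_N$ for all large $N$. Choosing $N>\max h$ in Proposition \ref{p:low} gives $\mu=0$, so $w$ is critical. Then $2a\cD H=-f$ by \eqref{dF2}, and \eqref{mp} holds for $\xi=e^{-2w}(h-s)\geq0$. It takes the form $\cD\xi\leq C\xi$. By the strong maximum principle and \eqref{pos}, $h>s$ everywhere. This proves Theorem \ref{t:main}.

\section{Conformally flat, pinched and Einstein metrics}\label{s:cases}

\subsection{The conformally flat case}

\begin{pfn}{Corollary \ref{c:lcf}}
The Chern--Gauss--Bonnet formula
$$
8\pi^2\chi(M)=\int\big(\tfrac14|W|^2+2Q\big)
$$
gives $\kappa=4\pi^2b\,\chi(M)\geq0$. If the Yamabe invariant is negative, Theorem \ref{t:main} applies.

In the other cases $[g]$ contains a locally homogeneous metric, which has constant $U$-curvature. If the Yamabe invariant is zero, the scalar-flat representative has $Q=-\frac14|Ric|^2$ and $\int Q\geq0$, so it is flat. If it is positive and $\chi(M)>0$, then $(M,g)$ is conformal to the round $S^4$ or $\mathbb{RP}^4$, by \cite{Gur94}. If it is positive and $\chi(M)=0$, we use the borderline case of the sphere theorem of \cite{CGY03}. This states that a closed four-manifold with positive Yamabe invariant and $\int|W|^2=16\pi^2\chi(M)$, not diffeomorphic to $S^4$ or $\mathbb{RP}^4$, is conformal to $\mathbb{CP}^2$ or to an isometric quotient of $\mathbb R\times S^3$.
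\end{pfn}

\subsection{The pinched case}

\begin{pfn}{Corollary \ref{c:pinch}}
The second inequality in \eqref{H} reads
\begin{align}
114s^2+12sR+|W|^2&\leq0\qquad\text{for }F_P,\label{HP}\\
402s^2+36sR+13|W|^2&\leq0\qquad\text{for }F_\tau.\nonumber
\end{align}
In both cases $\omega>0$, so $\int Q\geq0$ implies $\kappa\geq0$. For $(i)$ it suffices to take $s=-R/19$ and $s=-3R/67$ respectively.

For $(ii)$ we first check that $\int Q\geq0$. Let $K_{ij}$ be the sectional curvatures in an orthonormal eigenbasis of $Ric$, and put
$$
d_1=|K_{12}-K_{34}|,\qquad d_2=|K_{13}-K_{24}|,\qquad d_3=|K_{14}-K_{23}|.
$$
The trace-free Ricci tensor satisfies $|E|^2=\sum d_i^2$. With $d=\sum d_i$, the pinching gives $d_i\leq3$ and $-R/2\geq6+d$. Hence
$$
R^2-3|Ric|^2=\tfrac14R^2-3|E|^2\geq(6+d)^2-9d>0.
$$

Next let $r=-R/12\in[1,4]$, and let $\lambda_1^\pm\leq\lambda_2^\pm\leq\lambda_3^\pm$ be the eigenvalues of $W^\pm$ on $\Lambda^\pm$. Then $|W|^2=4\sum_{i,\pm}(\lambda_i^\pm)^2$. For unit forms $\varphi^\pm\in\Lambda^\pm$, the forms $(\varphi^+\pm\varphi^-)/\sqrt2$ represent two orthogonal planes. The sum of their sectional curvatures is
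$$
-2r+\langle W^+\varphi^+,\varphi^+\rangle+\langle W^-\varphi^-,\varphi^-\rangle\in[-8,-2].
$$
So $\lambda_3^++\lambda_3^-\leq2(r-1)$ and $|\lambda_1^+|+|\lambda_1^-|\leq2(4-r)$. Since $W^\pm$ is trace-free, $\sum_i(\lambda_i^\pm)^2$ is at most $6(\lambda_1^\pm)^2$ and at most $6(\lambda_3^\pm)^2$. Thus
$$
|W|^2\leq96\min\{r-1,4-r\}^2.
$$
Take $s=1$, so that $R<-6s$. The left-hand side of \eqref{HP} is at most
$$
114-144r+96\min\{r-1,4-r\}^2.
$$
This function is convex on $[1,\frac52]$, equals $-30$ at both ends of that interval, and decreases on $[\frac52,4]$. So \eqref{H} holds, and Theorem \ref{t:main} applies.
\end{pfn}

\subsection{The Einstein case}

As in \cite{EM}, we test the equation with a function of $w$. For a suitable exponential the leading terms form an exact square.

\medskip

\begin{pfn}{Theorem \ref{t:uniq}}
For $(i)$, let $w$ be critical with $h\geq0$, normalized by $\fint e^{4w}=1$. Since $g$ is critical, $U+\kappa m_w=\kappa(e^{4w}-1)/|M|$. Moreover
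$$
2Vg+T=2hg+2b\big(Ric-\tfrac R3g\big)\geq0.
$$
Take $\psi=a(e^{w/a}-1)$ in \eqref{dF}. Then $\n\psi=e^{w/a}\n w$ and $a\D\psi=e^{w/a}(a\D w+G)$, so
$$
0\geq a\int e^{-w/a}(\D\psi)^2+2\kappa\fint(e^{4w}-1)\psi.
$$
Both integrands are non-negative. Hence $\psi$ is harmonic, and $w$ is constant.

Under the assumptions of $(ii)$, $U$ is constant, $\kappa>0$ and $Ric=\frac R4g\geq\frac R3g$. So $(i)$ applies. Suppose first that $\omega=0$. By Theorem \ref{t:main} with $s=0$, the minimum of $F$ among smooth $w$ with $\hat R\leq0$ is attained, and every minimizer is critical. By $(i)$ the minimizers are the constants, which proves the claim. If $\omega>0$ and $|W|$ is constant, the additional term
$$
-\omega I[w]=\omega\Big(\int|W|^2\Big)\log\fint e^{4(w-\overline w)}
$$
is non-negative by Jensen's inequality, and the claim follows from the case $\omega=0$.
\end{pfn}

\end{document}
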